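# Darcy's law in random porous media: sharp convergence rates and large-scale regularity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a quantitative homogenization theory for Stokes flow with the no-slip condition in a random porous medium whose solid fraction is of order one. The correctors fluctuate at the central-limit scale, and large-scale Lipschitz, $C^{1,\alpha}$ and Liouville theorems hold. The error in Darcy's law is of order $\varepsilon$ in $\mathbb R^d$ for $d\ge3$, $\varepsilon|\log\varepsilon|^{1/2}$ in $\mathbb R^2$, and $\sqrt\varepsilon$ in bounded domains, where we also prove a matching lower bound. No uniform separation, regularity or connectivity of the pores is assumed. In particular, the results hold for flow through a percolation cluster in the entire supercritical phase.

## 1. Introduction

### 1.1 The problem and earlier work

Let $\mathcal F\subset\mathbb R^d$, $d\ge2$, be the open fluid region of a porous medium, and consider
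$$-\varepsilon^2\Delta u_\varepsilon+\nabla p_\varepsilon=f,\quad \operatorname{div}u_\varepsilon=0\ \text{ in }U\cap\varepsilon\mathcal F,\qquad u_\varepsilon=0\ \text{ on }\partial(U\cap\varepsilon\mathcal F).\tag{1.1}$$
Darcy's law says that $u_\varepsilon\rightharpoonup K(f-\nabla\bar p)$ for a constant permeability matrix $K$.

For **periodic** $\mathcal F$, it was proved by Tartar [Ta] and Allaire [A]. The sharp rate $\sqrt\varepsilon$ in all dimensions is due to Shen [S1]. It was extended to more general geometry and data by Balazi–Allaire–Omnes [BAO] and Lozinski [Lo]. Shen [S2] proved the large-scale regularity estimates.

For **random** $\mathcal F$ with solid fraction of order one, Beliaev and Kozlov [BK] proved Darcy's law under connectivity assumptions, without a rate. Giunti [Giu] treated Poisson holes of vanishing volume fraction. Quantitative stochastic theories exist for elliptic equations [AKM, GNO], for harmonic functions on percolation clusters [AD, D], and for freely suspended particles [DG]. In those problems the limit equation has the same type as the original one, which is not so for (1.1).

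To my knowledge, no rate, corrector bound or large-scale regularity theorem was known for (1.1) in a random medium with solid fraction of order one, even for well-separated smooth obstacles. We prove all three.

### 1.2 The media

Distances are measured in the sup norm. Write $Q_R(x)=x+(-R,R)^d$ and $Q_R=Q_R(0)$. The *cell* of a site $z\in\mathbb Z^d$ is $\square_z=Q_{1/2}(z)$.

Let $\omega=(\omega_z)_{z\in\mathbb Z^d}$ be i.i.d., and let $\mathcal F=\mathcal F(\omega)$ be a measurable random open set. We assume that shifting $\omega$ by $z\in\mathbb Z^d$ shifts $\mathcal F$ by $z$, and that $\mathcal F\cap\overline{\square_0}$ is determined by $(\omega_z)_{|z|\le2}$.

Fix $M\ge2$. A site $z$ is *good* if the following two conditions hold, and *bad* otherwise.

* **(G1)** $M^{-1}\le|\mathcal F\cap\square_z|\le1-M^{-1}$.
* **(G2)** Every $h\in L^2(\mathcal F\cap Q_{3/2}(z))$ of mean zero, extended by zero, equals $\operatorname{div}\psi$ for some $\psi\in H^1_0(\mathcal F\cap Q_3(z))$ with $\|\psi\|_{H^1}\le M\|h\|_{L^2}$.

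Our only hypothesis is that, for some $M$,
$$\mathbb P[0\text{ is bad}]\le c_d,\tag{H}$$
where $c_d>0$ depends only on $d$. Nothing is assumed about $\mathcal F$ near bad sites.

The periodic media of [S2] satisfy (H). Section 7 shows that the following models do too, after a dilation and the removal of small closed pores. Neither operation affects the theorems.

* **(a)** The interior of the union of the closed cells at the open sites of Bernoulli site percolation, for every parameter in $(p_c,1)$.
* **(b)** The union of Poisson unit balls, for every supercritical intensity.
* **(c)** The complement of Poisson unit balls, for every intensity below the percolation threshold of the balls. For $d=2$ this is the whole supercritical phase of the fluid [MR].

### 1.3 Notation

Functions on $\mathbb Z^d$ are identified with functions constant on cells. We put $[v](z)=\|v\|_{L^2(\square_z)}$ and
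$$\|F\|_{a,Q}=\Big(\frac1{|Q|}\int_Q|F|^a\Big)^{1/a},\qquad\|F\|_{a,L}=\|F\|_{a,Q_L},\qquad\mathcal E(u,v)=\int\nabla u:\nabla v.$$
Constants $C,c$ depend on $d$, $M$ and the fixed data of each statement. Repeated indices are summed.

We write $X=\mathcal O(a)$ if $\|X\|_{L^q(\mathbb P)}\le Cq^Ca$ for all $q\ge2$. Equivalently, $X/a$ has a bounded stretched exponential moment. This notation is stable under products by Hölder's inequality, and under $\ell^2$ sums by Minkowski's inequality. Set
$$\mu(R)=\log^{1/2}(3+R)\quad(d=2),\qquad\mu(R)=1\quad(d\ge3).$$

For open $O$, let $H(O)$ consist of the vector fields $v$ with $\chi v\in H^1_0(\mathcal F)$ for all $\chi\in C_c^\infty(O)$. This space depends only on $\mathcal F\cap O$. Put $H=H(\mathbb R^d)$. Let $V(O)$ consist of the divergence-free $v\in H$ with $\nabla v\in L^2$ and $v=0$ outside $O$. Let $V_c(O)$ consist of those with compact support in $O$.

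A *solution in $O$ with force $f$* is a divergence-free $u\in H(O)$ such that $\mathcal E(u,\psi)=\int f\cdot\psi$ for all $\psi\in V_c(O)$. It is *free* if $f=0$. Adding a gradient to $f$ does not change this notion.

Since pores may have arbitrarily thin necks, we work with the *coarse pressure* $P$ of Section 2.3. Its value $P(z)$ is the mean pressure in the fluid part of a good cell near $z$.

### 1.4 Results

Assume (H).

**Theorem A (correctors).** There are $\mathbb Z^d$-stationary solutions $W_j$ in $\mathbb R^d$ with force $e_j$ and coarse pressure $\Pi_j$ such that, with $W=(W_1,\dots,W_d)$, the matrix $K=\mathbb E\int_{\square_0}W$ is symmetric and $c\le K\le C$. Moreover, for $R\in\mathbb N+\frac12$ and $x,y\in\mathbb Z^d$,
$$\|W\|_{H^1(\square_0)}=\mathcal O(1),\qquad\frac1{|Q_R|}\int_{Q_R}W-K=\mathcal O(R^{-d/2}),\qquad\Pi(x)-\Pi(y)=\mathcal O(\mu(|x-y|)).$$

**Theorem B (large-scale regularity).** For $\alpha\in(0,1)$ there is a random radius $\mathcal R=\mathcal O(1)$ with the following property. If $\mathcal R\le L\le R$ and $u$ is a solution in $Q_R$ with force $f$, then
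$$\|\nabla u\|_{2,L}+\Big(\frac RL\Big)^{\alpha}\inf_{\xi\in\mathbb R^d}\|\nabla u-\nabla W\xi\|_{2,L}\le C\big(\|\nabla u\|_{2,R}+R^\alpha|f|_{C^\alpha(Q_R)}\big),$$
where $|f|_{C^\alpha}$ is the Hölder seminorm. Almost surely, every free solution in $\mathbb R^d$ with $\|\nabla u\|_{2,R}=O(R^\beta)$ for some $\beta<1$ has the form $W\xi$.

Next let $f\in C_c^\infty(\mathbb R^d;\mathbb R^d)$, and let $U$ be $\mathbb R^d$ or a bounded smooth domain. Let $u_\varepsilon$ be the variational solution of (1.1), so that $u_\varepsilon(\varepsilon\,\cdot)\in V(U/\varepsilon)$. If $P$ is the coarse pressure of $u_\varepsilon(\varepsilon\,\cdot)$, put $P_\varepsilon=\varepsilon P(\cdot/\varepsilon)$. Let $\bar g=f-\nabla\bar p\in L^2(U)$ solve Darcy's problem
$$\operatorname{div}K\bar g=0\ \text{ in }U,\qquad n\cdot K\bar g=0\ \text{ on }\partial U.$$

**Theorem C (rates).** Let $0<\varepsilon\le\frac12$. Put $\mathfrak e=\varepsilon\mu(1/\varepsilon)$ if $U=\mathbb R^d$, and $\mathfrak e=\sqrt\varepsilon$ if $U$ is bounded. Then
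$$\big\|\varepsilon\nabla u_\varepsilon-\bar g_j\,(\nabla W_j)(\cdot/\varepsilon)\big\|_{L^2(U)}=\mathcal O(\mathfrak e).\tag{1.2}$$
For $1\le a<2$, every cube $Q$, and every cube $Q'\Subset U$,
$$\|u_\varepsilon-W(\cdot/\varepsilon)\bar g\|_{L^a(U\cap Q)}+\inf_{c\in\mathbb R}\|P_\varepsilon-\bar p-c\|_{L^2(Q')}=\mathcal O(\mathfrak e).\tag{1.3}$$
In models (b) and (c), if $U$ is bounded and $\bar g\not\equiv0$ on $\partial U$, the $L^2(\mathbb P)$ norm of the left side of (1.2) is at least $c\sqrt\varepsilon$ for small $\varepsilon$.

The whole-space rates and the scalings in Theorem A are those known to be optimal for uniformly elliptic equations [AKM]. We do not prove lower bounds for them here, and we do not optimize the stochastic integrability.

### 1.5 Method

The equation controls the pressure only in part of the medium, and resampling the medium changes the space of admissible velocities. We handle both difficulties by using multipliers that are constant on bad regions, and by routing all divergence errors around those regions as lattice flows. This yields a cut-off operator for incompressible fields (Lemma 3.1), which gives both a Meyers estimate and a resampling estimate.

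Several ideas are borrowed. Meyers estimates above a random scale come from [AD], and resampling on percolation clusters from [D]. Closing a sensitivity estimate on itself ("buckling") comes from [GNO, DG, CG]. The compactness method comes from [AL, S2], and oscillating test functions from [Ta]. Cell-to-cell flux fields appear in the periodic case in [Lo].

## 2. Reduction to a network

### 2.1 Two random lengths

Sites are *adjacent* if their distance is 1. The *hull* of a finite connected component $\mathcal C$ of bad sites is the complement of the infinite component of $\mathbb Z^d\setminus\mathcal C$. Define
$$m(x)=20+\sup_{\mathcal C}\Big(\operatorname{diam}\mathcal C-\tfrac1{100}\operatorname{dist}(x,\operatorname{hull}\mathcal C)\Big)_+,\qquad\lambda=m^{2d},\qquad Q^z=Q_{m(z)}(z).$$
Set $m=\infty$ if some bad component is infinite.

Call $Q_L(x)$ *regular* if $L\ge L_0$ and $\|\lambda\|_{8d,Q_{10L}(x)}\le A_0$. Here $A_0$ and then $L_0$ are large constants depending only on $d$. Since $m$ is Lipschitz, regularity gives $\lambda\le CL^{1/8}$ on $Q_{10L}(x)$. We may therefore arrange that
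$$m\le L^{1/4}\le L/100\quad\text{on }Q_{10L}(x).\tag{2.1}$$
Put
$$r(x)=1+\sup\{L-\tfrac1{100}|x-y|:\ Q_L(y)\text{ is not regular}\}.$$
Both $m$ and $r$ are $\frac1{100}$-Lipschitz. Every $Q_L(x)$ with $L\ge r(x)$ is regular, and $r\ge100m$.

For $N$ a large power of 3, let $\omega^N$ be the $N$-periodic extension of $\omega|_{Q_{N/2}}$.

**Lemma 2.1.** If $c_d$ is small, then $\mathbb P[m(x)>n]\le Ce^{-cn}$ and $\mathbb P[r(x)>n]\le Ce^{-n^c}$. The same bounds hold for $\omega^N$ when $n\le N$.

*Proof.* Goodness has range of dependence 10. By the Peierls argument, the bad component of a given site has diameter at least $n$ with probability at most $e^{-n}$. A union bound gives the estimate for $m$.

Let $k=16d^2$, so that $\lambda^{8d}=m^k$. Given $L$, put $l=L^{1/(4k)}$, and define $m_l$ like $m$ but using only components of diameter at most $l$. Outside an event of probability $CL^de^{-cl}$, we have $m=m_l$ on $Q_L$. The field $m_l^k$ has bounded mean, is at most $CL^{1/4}$, and has range of dependence $Cl$. Split the cells into $Cl^d$ classes of independent variables and apply Hoeffding's inequality. This gives
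$$\mathbb P[\|\lambda\|_{8d,L}>C]\le Ce^{-L^c}.$$
If $r(0)>n\ge2L_0$, some $Q_L(y)$ with $L>n-1$ and $|y|\le100L$ is not regular. Then $\|\lambda\|_{8d,L'}\ge cA_0$ for a dyadic $L'\ge n$. Sum over $L'$.

For $\omega^N$, the Peierls bound holds up to diameter $N/4$, and averages over cubes larger than a period are controlled by the average over one period. So the same proof applies. ∎

From now on we consider configurations with $r<\infty$.

Two hulls are either nested or at distance at least 2. Indeed, if neither component lies in the hull of the other, the hulls are disjoint. Adjacent sites of two disjoint hulls would belong to the two components, which is impossible.

We call the maximal hulls *islands*, and write $\mathcal G$ for the set of sites in no island. Sites of $\mathcal G$ are good. For an island $I$, the set $\partial I$ of outside sites adjacent to $I$ lies in $\mathcal G$.

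The set $\partial I$ is connected, by the following argument from [Ti]. Suppose it splits into nonempty, mutually nonadjacent parts $S_1,S_2$. Every triangle of the adjacency graph has an even number of edges joining $I$ to $S_1$. Triangles generate all cycles, so the same holds for every cycle. But $I$ and its complement are connected, so some cycle has exactly one such edge.

Let $z_I$ be the lexicographically first site of $\partial I$. Put $\hat z=z_I$ for $z\in I$, and $\hat z=z$ for $z\in\mathcal G$. Let $\rho_z$ be the indicator of $\mathcal F\cap\square_{\hat z}$, normalized to have integral 1.

### 2.2 Three constructions

For $S\subset\mathbb Z^d$ put $S^+=\bigcup_{z\in S}Q^z$. A point $x$ lies in at most $Cm(x)^d$ of the cubes $Q^z$, and $m(z)$ is comparable to $m(x)$ for each of them.

**Poincaré inequalities.** By (G1), a field $v\in H$ vanishes on a subset of measure at least $1/M$ of every good cell. Since $\square_{\hat z}\subset Q^z$, we obtain
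$$[v]\le C[\nabla v]\ \text{ on }\mathcal G,\qquad\|v\|_{L^2(Q^z)}\le Cm(z)^{1+d/2}\|\nabla v\|_{L^2(Q^z)},\qquad\|\lambda^{-1}[v]\|_{\ell^2(S)}\le C\|\nabla v\|_{L^2(S^+)}.\tag{2.2}$$

**Lifting flows.** Write $D_iP(z)=P(z+e_i)-P(z)$ and $D_i^-P(z)=P(z)-P(z-e_i)$. A *flow* is a map $J:\mathbb Z^d\to\mathbb R^d$, and $\operatorname{div}J=D_i^-J_i$. Let $\mathsf J[v]_i(z)$ be the flux of a field $v$ from $\square_z$ to $\square_{z+e_i}$. Then $\operatorname{div}\mathsf J[v](z)=\int_{\square_z}\operatorname{div}v$.

For good $y$, let $B_yh$ be the solution of least norm in (G2). If $y'$ is adjacent to $y$ and both lie in $\mathcal G$, then $B_y(\rho_y-\rho_{y'})$ is defined.

Given $z$ and $z'=z+e_i$, join $\hat z$ to $\hat z'$ as follows. If both $z,z'$ lie in $\mathcal G$, use one step. Otherwise both lie in $I\cup\partial I$ for a single island $I$, and we use the lexicographically first shortest path in $\partial I$. Summing the fields above along this path gives $\psi_{z,i}\in H$ with
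$$\operatorname{div}\psi_{z,i}=\rho_z-\rho_{z+e_i},\qquad\operatorname{supp}\psi_{z,i}\subset Q^z,\qquad\|\psi_{z,i}\|_{H^1}\le Cm(z)^d.\tag{2.3}$$
These constructions commute with lattice shifts. Put $\Psi J=\sum_{z}J_i(z)\psi_{z,i}$, so that $\operatorname{div}\Psi J=\sum_z(\operatorname{div}J)(z)\rho_z$.

Call $h\in L^2_{\rm loc}$ *admissible* if it vanishes outside $\mathcal F$ and on the cells of all islands. Suppose that $h$ is admissible and that $\operatorname{div}J=\bar h$, where $\bar h(z)=\int_{\square_z}h$. Define
$$\mathcal B(h,J)=\sum_{z\in\mathcal G}B_z\big(h1_{\square_z}-\bar h(z)\rho_z\big)+\Psi J\ \in H.$$
Then
$$\operatorname{div}\mathcal B(h,J)=h,\qquad\|\mathcal B(h,J)\|_{H^1}\le C\big(\|h\|_{L^2}+\|\lambda J\|_{\ell^2}\big).\tag{2.4}$$

**Flattening.** Given a Lipschitz function $\eta$, assign the value $\eta(z_I)$ to every corner of every cell of an island $I$. Assign $\eta(x)$ to every other corner $x$. This is consistent because distinct islands share no corner. Let $\tilde\eta$ be the multilinear interpolation of these values. It is constant on the cells of each island, and
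$$|\tilde\eta-\eta|+|\nabla\tilde\eta|\le Cm(z)\sup_{Q^z}|\nabla\eta|\quad\text{on }\square_z.\tag{2.5}$$
If $v\in H$ is divergence-free, then $\operatorname{div}(\tilde\eta v)=v\cdot\nabla\tilde\eta$ is admissible. By (2.2),
$$[v\otimes\nabla\tilde\eta](z)\le C\|\nabla\tilde\eta\|_{L^\infty(\square_z)}[\nabla v](z).\tag{2.6}$$

### 2.3 The coarse pressure

Let $u$ be a solution in $O$ with force $f$, and let $S$ be a lattice box with $S^+\Subset O$. Define $P$ on $S$, up to a constant, by
$$D_iP(z)=\int f\cdot\psi_{z,i}-\mathcal E(u,\psi_{z,i}).\tag{2.7}$$
This is consistent, because the signed sum of the $\psi_{z,i}$ around a lattice square belongs to $V_c(O)$. If $u$ has a square-integrable pressure $p$, then $P(z)=\int p\rho_z$. By (2.3),
$$\|\lambda^{-1}DP\|_{\ell^2(S)}\le C\big\||\nabla u|+|f|\big\|_{L^2(S^+)}.\tag{2.8}$$

**Lemma 2.2.** Let $\psi\in H$ have admissible divergence and compact support inside the box formed by the cells of $S$. Then
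$$\Big|\mathcal E(u,\psi)-\int f\cdot\psi-\int P\operatorname{div}\psi\Big|\le C\sum_z[\operatorname{div}\psi](z)\,\big\||\nabla u|+|f|\big\|_{L^2(Q_3(z))}.$$

*Proof.* Put $J=\mathsf J[\psi]$ and test the equation with $\psi-\mathcal B(\operatorname{div}\psi,J)\in V_c(O)$. By (2.7),
$$\mathcal E(u,\Psi J)-\int f\cdot\Psi J=-\sum J\cdot DP=\int P\operatorname{div}\psi.$$
The terms containing $B_z$ give the right side. ∎

Fix exponents $1<t<s<2$ by
$$\frac1s=\frac12+\frac1{8d},\qquad\frac1t=\frac12+\frac1{4d},\qquad\frac1{t'}=\frac12-\frac1{4d}.$$
If $Q_L$ is regular, Hölder's inequality turns (2.2) and (2.8) into
$$\|v\|_{t,5L}\le C\|\nabla v\|_{2,6L},\qquad\|DP\|_{t,5L}\le C(\|\nabla u\|_{2,6L}+\|f\|_{2,6L}).\tag{2.9}$$

Let $S$ be a lattice box or cubical annulus with all dimensions comparable to $L$. Since $1/t-1/t'=1/(2d)<1/d$, the discrete Sobolev–Poincaré inequality gives
$$\inf_c\|P-c\|_{t',S}\le CL\|DP\|_{t,S}.\tag{2.10}$$
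Now let $\bar h$ have sum zero on $S$. By duality from (2.10), or from the $\ell^1$ Poincaré inequality, $\bar h$ is the divergence of a flow $J$ on the edges of $S$ satisfying, respectively,
$$\|J\|_{t',S}\le CL\|\bar h\|_{t,S}\qquad\text{or}\qquad\|J\|_\infty\le CL\|\bar h\|_\infty.\tag{2.11}$$

## 3. Deterministic estimates

In the next two lemmas $Q_L$ is a regular cube, whose centre we omit from the notation. Fix $0\le\eta\le1$, equal to 1 on $Q_{3L}$ and supported in $Q_{4L}$, with $|\nabla\eta|\le C/L$. Let $A$ be the union of the cells centred in $Q_{5L}\setminus Q_{2L}$. By (2.1), $\nabla\tilde\eta$ is supported in $A$.

**Lemma 3.1 (incompressible cut-off).** Let $v\in H^1(Q_{6L})$ be divergence-free, with $v\in H(Q_{6L}\setminus\overline{Q_L})$. There is $\phi\in H$, compactly supported in $Q_{6L}\setminus\overline{Q_L}$, such that $v^{\rm in}=\tilde\eta v-\phi$ is divergence-free and
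$$\|\nabla v^{\rm in}-\tilde\eta\nabla v\|_{2,6L}\le C\|1_A[\nabla v]\|_{s,6L}.$$
In particular, $\|\nabla v^{\rm in}\|_{L^2}\le C\|\nabla v\|_{L^2(Q_{6L})}$.

*Proof.* Put $h=v\cdot\nabla\tilde\eta$ and $Y=\|1_A[\nabla v]\|_{s,6L}$. The function $h$ is admissible and has integral zero. By (2.5), (2.6) and Hölder's inequality,
$$\|[v\otimes\nabla\tilde\eta]\|_{t,6L}\le CL^{-1}\|m\|_{8d,6L}\,Y\le CL^{-1}Y.$$
The inclusion $\ell^t\subset\ell^2$ then gives $\|v\otimes\nabla\tilde\eta\|_{2,6L}\le CL^{-3/4}Y$.

By (2.11), there is a flow $J$ in $A$ with $\operatorname{div}J=\bar h$ and $\|J\|_{t',6L}\le CY$. Hence $\|\lambda J\|_{2,6L}\le\|\lambda\|_{4d,6L}\|J\|_{t',6L}\le CY$. Take $\phi=\mathcal B(h,J)$ and use (2.4). ∎

Letting $L\to\infty$ shows that $V_c(\mathbb R^d)$ is dense in $V(\mathbb R^d)$.

**Lemma 3.2 (Caccioppoli inequality).** A free solution $u$ in $Q_{6L}$ satisfies
$$\|\nabla u\|_{2,L}^2\le CL^{-1/2}\|\nabla u\|_{2,6L}^2+C\|\nabla u\|_{2,6L}\;L^{-1}\inf_c\|P-c\|_{t',5L}.$$

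*Proof.* Apply Lemma 2.2 with $\psi=\tilde\eta u$. Since $|\nabla\tilde\eta|\le CL^{-3/4}$, (2.6) gives
$$\int\tilde\eta|\nabla u|^2\le\int(P-c)\,u\cdot\nabla\tilde\eta+CL^{-3/4}\int_{Q_{6L}}|\nabla u|^2.$$
As in the previous proof, $\|u\cdot\nabla\tilde\eta\|_{t,6L}\le CL^{-1}\|\nabla u\|_{2,6L}$. Hölder's inequality finishes the proof. ∎

Partition $\mathbb R^d$ into the maximal triadic cubes $T=3^j\square_z$ whose side is at most $\inf_Tr$. We call them *blocks*. On a block, the side lies between $r/4$ and $r$. Let $\langle F\rangle$ be the function equal to $\|F\|_{2,T}$ on each block $T$.

**Lemma 3.3 (Meyers estimate).** There is $p=p(d,M)>2$ with the following property. Let $v\in H$ be divergence-free, and suppose $\mathcal E(v,\psi)=\int G:\nabla\psi$ for all $\psi\in V_c(\mathbb R^d)$. Then, for every cube $Q$,
$$\|\langle\nabla v\rangle\|_{p,Q}\le C\|\langle\nabla v\rangle\|_{2,2Q}+C\|\langle G\rangle\|_{p,2Q}.$$

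*Proof.* Put $w=\langle\nabla v\rangle$. We claim that for every $\theta>0$ and every $Q=Q_L(y)$,
$$\|w\|_{2,Q}^2\le\theta\|w\|_{2,20Q}^2+C_\theta\|w\|_{s,20Q}^2+C_\theta\|\langle G\rangle\|_{2,20Q}^2.\tag{3.1}$$
The Gehring–Giaquinta–Modica lemma [Gia, Ch. V, Prop. 1.1] states that (3.1), for all cubes and one sufficiently small $\theta$, implies the conclusion. The dilation factor 20 is reduced to 2 by covering.

If $L<r(y)$, each block meeting $Q$ fills a fixed fraction of $2Q$. So $\sup_Qw\le C\|w\|_{s,2Q}$, which gives (3.1).

If $L\ge r(y)$, then $3Q$ is regular. Testing with the corresponding $v^{\rm in}$ gives
$$\|\nabla v\|_{2,3Q}^2\le C\|\nabla v\|_{2,18Q}\big(\|[\nabla v]\|_{s,18Q}+\|G\|_{2,18Q}\big).$$
Blocks meeting $Q$ lie in $3Q$, and blocks meeting $18Q$ lie in $20Q$. Also $\int_T[\nabla v]^s\le\int_Tw^s$ by Jensen's inequality. Young's inequality now gives (3.1). ∎

## 4. Correctors: proof of Theorem A

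### 4.1 The periodized problem

In Sections 4.1–4.3 the medium is $\omega^N$, and global integrals and distances are taken on $\mathbb T=\mathbb R^d/N\mathbb Z^d$. Let $\mathcal A_N=\{\sup r\le N/100\}$. By Lemma 2.1,
$$\mathbb P[\mathcal A_N^c]\le Ce^{-N^c},\qquad r(0)1_{\mathcal A_N}=\mathcal O(1).$$
On $\mathcal A_N$ the partition into blocks is periodic, and $\|\lambda\|_{2,\mathbb T}\le C$.

Let $V_{\mathbb T}$ be the space of periodic divergence-free fields in $H$. Fix a Euclidean unit vector $\xi$. On $\mathcal A_N$, let $W\in V_{\mathbb T}$ solve
$$\mathcal E(W,\psi)=\int\xi\cdot\psi\qquad\text{for all }\psi\in V_{\mathbb T}.$$
Periodizing test functions shows that $W$ is a solution in $\mathbb R^d$ with force $\xi$. Let $\Pi$ be its coarse pressure. Off $\mathcal A_N$, put $W=0$ and $\Pi=0$. Then $W$ and $D\Pi$ are stationary.

The periodization of $\sum_{k=0}^{N-1}\psi_{z+ke_i,i}$, with $i$ fixed, is divergence-free. Hence $\Pi$ is periodic and $\mathbb E\,D\Pi=0$.

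Let $x_z=\int x\rho_z$. Then $|x_z-z|\le m(z)$, and $\int\psi_{z,i}=x_{z+e_i}-x_z$. Consequently,
$$W\text{ is also a free solution, with coarse pressure }\Pi(z)-\xi\cdot x_z.\tag{4.1}$$

On $\mathcal A_N$ we have
$$c\le N^{-d}\int\xi\cdot W=\|\nabla W\|_{2,\mathbb T}^2\le C.\tag{4.2}$$
The upper bound follows from (2.2). For the lower bound, test with the lift $\Psi\xi$ of the constant flow. This field lies in $V_{\mathbb T}$, has mean $\xi$, and satisfies $\|\nabla\Psi\xi\|_{2,\mathbb T}\le C$.

A *profile* is a positive function $\gamma(y)$ of $|y|$ such that $\gamma$ is nonincreasing and $(1+|y|)^d\gamma$ is nondecreasing. It satisfies $\gamma(y')\le(1+|y-y'|)^d\gamma(y)$. Write $\|\gamma\|$ for its $\ell^2$ norm. An *observable with profile $\gamma$* is a random variable
$$F=\sum_y\mathcal L_y(W)+\sum_yJ(y)\cdot D\Pi(y).$$
Here $\mathcal L_y$ is a deterministic linear functional on $H^1(\square_y)$ of norm at most $\gamma(y)$, and $J$ is a deterministic flow with $|J|\le\gamma$.

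**Proposition 4.1.** Uniformly in $N$, we have $\|W\|_{H^1(\square_0)}+|D\Pi(0)|=\mathcal O(1)$, and $F-\mathbb EF=\mathcal O(\|\gamma\|)$ for every observable.

For a sufficiently large exponent $a=a(d)$, define the stationary field
$$X(y)=r(y)^a\big(1+\|\nabla W\|_{L^2(Q_{20r(y)}(y))}\big)1_{\mathcal A_N},\qquad y\in\mathbb Z^d.$$
We first bound fluctuations in terms of $X$. We then bound $X$ by a power less than one of the fluctuations.

### 4.2 Fluctuations in terms of $X$

Put $p_1=2p/(p-2)$.

**Lemma 4.2.** For $\nu>0$ and $q\ge2p_1$,
$$\|F-\mathbb EF\|_{L^q(\mathbb P)}\le C_\nu q^C\|\gamma\|\big(1+\|X(0)\|_{L^{(1+\nu)q}(\mathbb P)}\big).$$

*Proof.* **Step 1: the adjoint problem.** On $\mathcal A_N$, (2.7) gives $F=\mathcal L(W)+\int\xi\cdot\Psi J$, where
$$\mathcal L(\psi)=\sum_y\mathcal L_y(\psi)-\mathcal E(\psi,\Psi J).$$
Let $v\in V_{\mathbb T}$ solve $\mathcal E(v,\psi)=\mathcal L(\psi)$ for all $\psi\in V_{\mathbb T}$.

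By (2.2) and the Riesz theorem, $\mathcal L_y(\psi)=\int G_y:\nabla\psi$ for $\psi\in H$, where $G_y$ is supported in $Q^y$ and $\|G_y\|_{L^2}\le Cm(y)^{1+d/2}\gamma(y)$. Thus $v$ satisfies the equation of Lemma 3.3 with
$$G=\sum_yG_y-\nabla\Psi J,\qquad\langle G\rangle\le Cr^a\gamma.\tag{4.3}$$

**Step 2: resampling changes the network only locally.** Resample the variable at $z$, and mark the new objects with primes. Suppose that both configurations lie in $\mathcal A_N$. The fluid region changes only in $Q_3(z)$, and goodness changes only within distance 5 of $z$.

Bad components at distance greater than 6 from $z$ are common to both configurations. The remaining old components lie in $Q^z$. The remaining new components lie in the union of these with $Q_7(z)$, and hence also in $Q^z$. So all hulls not contained in $Q^z$ are common, and $m'\le m+2m(z)$.

It follows that $\psi_{y,i}=\psi'_{y,i}$ whenever $|y-z|>2m(z)$. Put $L=r(z)$ and $Q^*=Q_{6L}(z)$. Then
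$$\operatorname{supp}(\Psi J-\Psi'J)\subset Q^*,\qquad\|\Psi J-\Psi'J\|_{H^1}\le CL^{C}\gamma(z).\tag{4.4}$$
Here and in Step 3, exponents of $L$ depend only on $d$.

**Step 3: the change in $F$.** The two media agree outside $Q_L(z)$. So Lemma 3.1 for the old medium applies on $Q_L(z)$ to any field $\phi$ in $V_{\mathbb T}$ or $V'_{\mathbb T}$. The field $\phi^{\rm out}=\phi-\phi^{\rm in}$ vanishes near $\overline{Q_L(z)}$, and therefore belongs to $V_{\mathbb T}\cap V'_{\mathbb T}$. Hence $\phi^{\rm in}$ lies in the same space as $\phi$.

Put $w=W-W'$, $w^{\rm in}=W^{\rm in}-W'^{\rm in}$ and $w^{\rm out}=w-w^{\rm in}$. Since $\mathcal E(w,\cdot)$ vanishes on $V_{\mathbb T}\cap V'_{\mathbb T}$,
$$\mathcal E(w,w)=\mathcal E(w,w^{\rm in})=\mathcal E(w,W^{\rm in})-\mathcal E(W,W'^{\rm in})+\int\xi\cdot W'^{\rm in}.$$
Let $Y=L^{1+d/2}+\|\nabla W\|_{L^2(Q^*)}$. By Lemma 3.1 and the Poincaré inequality in $H^1_0(Q^*)$, the right side is at most $CY(Y+\|\nabla w\|_{L^2})$. Therefore $\|\nabla w\|_{L^2}\le CY$.

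Next, $\mathcal L(w^{\rm out})=\mathcal E(v,w^{\rm out})$ and $\mathcal E(v^{\rm out},w)=0$. Hence
$$\mathcal L(w)=\mathcal E(v^{\rm in},w)-\mathcal E(v,w^{\rm in})+\mathcal L(w^{\rm in}),$$
and every term on the right is localized in $Q^*$. Finally,
$$F-F'=\mathcal L(w)+\int\xi\cdot(\Psi J-\Psi'J)-\mathcal E(W',\Psi J-\Psi'J).$$
Together with (4.4), these identities give
$$|F-F'|\le Cr(z)^C\big(1+\|\nabla W\|_{L^2(Q^*)}\big)\big(\|\nabla v\|_{L^2(Q^*)}+\gamma(z)\big)=:\Delta_z.$$
The bound $\Delta_z$ does not depend on the resampled value.

**Step 4: summation over $z$.** Blocks meeting $Q^*$ lie in $Q_{8r(z)}(z)$. Since $r$ is $\frac1{100}$-Lipschitz, Fubini's theorem gives, for $a$ large,
$$\sum_z\Delta_z^2\le C\int X^2\big(\langle\nabla v\rangle^2+\gamma^2\big).$$
Put $Q(y)=Q_{(1+|y|)/10}(y)$. For every $\phi$ on $\mathbb T$, the three quantities
$$\int|\phi|^2,\qquad\int\|\phi\|^2_{2,Q(y)}\,dy,\qquad\int\|\phi\|^2_{2,2Q(y)}\,dy$$
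are comparable. Let $X^*=\sup_{R\ge1}\|X\|_{p_1,R}$ and $\Theta=1_{\mathcal A_N}\sup_{R\ge1}\|r^a\|_{p,R}$. By (4.3),
$$\|X\|_{p_1,Q(y)}\le CX^*,\qquad\|\langle G\rangle\|_{p,2Q(y)}\le C\Theta\gamma(y).$$
The energy estimate gives $\int\langle\nabla v\rangle^2\le\int\langle G\rangle^2\le C\Theta^2\|\gamma\|^2$. Apply Hölder's inequality and Lemma 3.3 on each $Q(y)$, and integrate in $y$. The result is
$$\sum_z\Delta_z^2\le C\big(X^*\Theta\|\gamma\|\big)^2.$$
The maximal ergodic theorem gives $\Theta=\mathcal O(1)$, and $\|X^*\|_{L^q(\mathbb P)}\le C\|X(0)\|_{L^q(\mathbb P)}$ for $q\ge2p_1$.

**Step 5: concentration.** Let $F^{(z)}$ denote $F$ with the variable at $z$ resampled. The moment form of the Efron–Stein inequality [BBLM] states that, for $q\ge2$,
$$\|F-\mathbb EF\|_{L^q(\mathbb P)}\le C\sqrt q\,\Big\|\Big(\sum_z\mathbb E\big[(F-F^{(z)})^2\mid\omega\big]\Big)^{1/2}\Big\|_{L^q(\mathbb P)}.$$
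Pairs of configurations in $\mathcal A_N$ are handled by Step 4 and Hölder's inequality. Since $|F|\le CN^C\|\gamma\|$ always, the remaining pairs contribute at most $CN^Ce^{-N^c/q}\|\gamma\|\le Cq^C\|\gamma\|$ to the norm on the right. ∎

### 4.3 Proof of Proposition 4.1

Work on $\mathcal A_N$, and write $\Phi(L)=\|\nabla W\|_{2,L}^2$. Let $L$ range over powers of 6. Suppose first that $C_1r(0)\le L\le N/12$, where $C_1\ge100$ is large.

Divide the sites of $Q_{5L}$ into $n^d$ boxes of nearly equal size. Apply (2.10) in each box and sum, using $t'>t$. This gives
$$L^{-1}\inf_c\|\Pi-c\|_{t',5L}\le Cn^{-1/2}\|D\Pi\|_{t,5L}+Y_L,$$
where $LY_L$ is the largest difference between two box averages of $\Pi$. Insert this into Lemma 3.2, using (4.1) and (2.9). Fixing $n$ and then $C_1$ large, we obtain
$$\Phi(L)\le\tfrac12\Phi(6L)+C(1+Y_L^2).\tag{4.5}$$
For $L>N/12$, we have $\Phi(L)\le C$ by (4.2).

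By the second bound in (2.11), $Y_L$ is the maximum of boundedly many observables $\sum J\cdot D\Pi$. They have mean zero and profile $C(L+|y|)^{-d}$, whose norm is at most $CL^{-d/2}$. Put
$$\beta=d(1-2/p),\qquad Z=\max_{C_1\le L\le N/12}L^{d/2-\beta/4}Y_L.$$
Summing Lemma 4.2 over $L$ gives
$$\|Z\|_{L^q(\mathbb P)}\le C_\nu q^C\big(1+\|X(0)\|_{L^{(1+\nu)q}(\mathbb P)}\big).\tag{4.6}$$

For the converse bound, iterate (4.5) to get $\Phi(L)\le C(1+L^{-d+\beta/2}Z^2)$ for all $L\ge C_1r(0)$. Hölder's inequality and Lemma 3.3 with $G=0$ give
$$\int_{Q_{20r(0)}}|\nabla W|^2\le Cr(0)^\beta\Big(\int_{Q_{L/4}}\langle\nabla W\rangle^p\Big)^{2/p}\le Cr(0)^\beta L^{d-\beta}\Phi(L).$$
Choose the least $L\ge C_1r(0)(1+Z)^{2/(d-\beta/2)}$. Then $\Phi(L)\le C$, and
$$X(0)\le Cr(0)^C(1+Z)^{1-\nu}1_{\mathcal A_N},\qquad\text{where }1-\nu=\frac{d-\beta}{d-\beta/2}<1.$$
Use this $\nu$ in (4.6). Since $(1+\nu)(1-\nu)<1$, Hölder's inequality gives
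$$\|1+Z\|_{L^q(\mathbb P)}\le Cq^C\|1+Z\|_{L^q(\mathbb P)}^{1-\nu}.$$
For fixed $N$ the variable $Z$ is bounded. Hence $Z=\mathcal O(1)$ and $X(0)=\mathcal O(1)$, uniformly in $N$. The proposition now follows from (2.2), (2.7) and Lemma 4.2. ∎

### 4.4 The limit $N\to\infty$

Denote the periodic correctors for $\xi=e_1,\dots,e_d$ by $(W^N,D\Pi^N)$. They are bounded in the Hilbert space with squared norm
$$\mathbb E\sum_z2^{-|z|}\big(\|W\|^2_{H^1(\square_z)}+|D\Pi(z)|^2\big).$$
Let $(W,D\Pi)$ be a weak subsequential limit, and normalize $\Pi(0)=0$.

By the Borel–Cantelli lemma, almost surely $\omega^N\in\mathcal A_N$ for all large $N$. On any fixed bounded set, the fluid regions, islands and fields $\psi_{z,i}$ of $\omega^N$ and $\omega$ then eventually agree. By Mazur's lemma, convex combinations of tails of the subsequence converge almost surely. So $W_j$ is a solution with force $e_j$ and coarse pressure $\Pi_j$.

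The limit is stationary. To see this, multiply a local linear functional of $W^N$ by a bounded function of finitely many $\omega_z$. For large $N$, the expectation of the product is unchanged when both factors are shifted by a fixed lattice vector. This identity passes to the weak limit.

The matrix $N^{-d}\int_{\mathbb T}W^N$ has entries $N^{-d}\mathcal E(W_i^N,W_j^N)$. So $K$ is symmetric, and $c\le K\le C$ by (4.2). Also $\mathbb E\,D\Pi=0$.

By weak lower semicontinuity, Proposition 4.1 holds for $(W,D\Pi)$ and finitely supported observables. By stationarity, the profile may be centred at any site. The bound extends to centred infinite sums when $\|\gamma\|<\infty$. These converge in every $L^q(\mathbb P)$, because the tail beyond radius $n$ has profile $\min(\gamma,\gamma(ne_1))$, whose norm tends to zero.

The profile $C(R+|y|)^{-d}$ gives the bound on averages in Theorem A.

For the pressure, let $R=|x-x'|\ge1$ and consider the profile
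$$\gamma_R(y)=(1+|y|)^{1-d}\frac R{R+|y|},\qquad\|\gamma_R\|\le C\mu(R).$$
Spread unit masses at $x$ and $x'$ over successive dyadic cubes, until both are uniform on a common cube of size $CR$. By (2.11), this produces a finitely supported unit flow from $x'$ to $x$, bounded by $C\gamma_R(\cdot-x)+C\gamma_R(\cdot-x')$. Thus $\Pi(x)-\Pi(x')$ is a sum of two centred observables with profile $C\gamma_R$. This proves Theorem A. ∎

**Lemma 4.3 (flux corrector).** There are fields $\sigma^j_{ik}=-\sigma^j_{ki}$ on $\mathbb Z^d$ such that
$$D_k^-\sigma^j_{ik}=\mathsf J[W_j]_i-K_{ij},\qquad\sigma(0)=0,\qquad\sigma(x)-\sigma(x')=\mathcal O(\mu(|x-x'|)).$$

*Proof.* Fix $j$ and put $\mathsf q=\mathsf J[W_j]-Ke_j$, a divergence-free flow. The field $\mathbb EW_j$ is periodic and divergence-free, so its flux through a cross-section of a cell equals the corresponding component of its mean. Hence $\mathbb E\mathsf q=0$.

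Let $\Gamma$ be the lattice fundamental solution, with $D_k^-D_k\Gamma=\delta_0$. It satisfies $|D\Gamma(y)|\le C(1+|y|)^{1-d}$ and $|D^2\Gamma(y)|\le C(1+|y|)^{-d}$ [LL, Ch. 4]. Put $\Gamma_k(x,y)=(D_k\Gamma)(x-y)-(D_k\Gamma)(-y)$ and
$$\sigma_{ik}(x)=\sum_y\big(\Gamma_k(x,y)\mathsf q_i(y)-\Gamma_i(x,y)\mathsf q_k(y)\big).$$
The kernel of $\sigma(x)-\sigma(x')$ is bounded by $C\gamma_R(\cdot-x)+C\gamma_R(\cdot-x')$. This gives both convergence and the stated bound. Finally,
$$D_k^-\sigma_{ik}(x)=\mathsf q_i(x)-\sum_y(D_k^-D_i\Gamma)(x-y)\,\mathsf q_k(y).$$
The last sum vanishes. Indeed, insert a cut-off at radius $n$ and sum by parts using $\operatorname{div}\mathsf q=0$. What remains is a centred observable with profile $C(n+|y|)^{-d}$, which tends to zero. ∎

## 5. Regularity: proof of Theorem B

By Section 4.4, Markov's inequality and a union bound over dyadic scales, there is $\mathcal R_0=\mathcal O(1)$ with $\mathcal R_0\ge r(0)$ such that, for all $R\ge\mathcal R_0$,
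$$\sup_{Q_{6R}}|\Pi|\le R^{1/2},\qquad\Big|\int_\Lambda(W-K)\Big|\le R^{d-1/2},\qquad\|\nabla W\|^2_{2,R}\le R.\tag{5.1}$$
Here $\Lambda\subset Q_{6R}$ is any box made of cells.

As in (4.1), $W\xi$ is a free solution with coarse pressure $P_\xi(z)=\xi_j\Pi_j(z)-\xi\cdot x_z$. After multiplying $\mathcal R_0$ by a constant, we have
$$c|\xi|\le\|\nabla W\xi\|_{2,R}\le C|\xi|\qquad(R\ge\mathcal R_0).\tag{5.2}$$
For the upper bound, Lemma 3.2 gives $\|\nabla W\|_{2,R}^2\le\frac1{12}\|\nabla W\|^2_{2,6R}+C$. Iterate this and use the last bound in (5.1). The lower bound follows from (2.9), the middle bound in (5.1), and $K\ge c$.

**Lemma 5.1.** There is $C_*$ such that for each $k\ge1$ there is $R_k$ with the following property. If $R\ge R_k\mathcal R_0$ and $u$ is a free solution in $Q_{6R}$, then
$$\inf_\xi\|\nabla u-\nabla W\xi\|_{2,6^{-k}R}\le C_*6^{-k}\|\nabla u\|_{2,6R}.$$

*Proof.* Take any sequence of media with the same $d$ and $M$, together with configurations, radii and free solutions such that $R/\mathcal R_0\to\infty$ and $\|\nabla u\|_{2,6R}=1$. It suffices to show that, along a subsequence, the left side has upper limit at most $C6^{-k}$, with $C$ independent of $k$.

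Normalize the coarse pressure $P$ of $u$ to have mean zero on $Q_{5R}$. Use (2.9), (5.1), (5.2) and the discrete form of the compact embedding $W^{1,t}\subset L^{t'}$. Along a subsequence the matrices $K$ converge, and on $Q_4$
$$u(R\,\cdot)\rightharpoonup\bar u,\qquad W(R\,\cdot)\rightharpoonup K\qquad\text{weakly in }L^t,$$
$$R^{-1}P(R\,\cdot)\to\bar p,\qquad R^{-1}P_\xi(R\,\cdot)\to-\xi\cdot x\qquad\text{strongly in }L^{t'}.$$
Moreover $\operatorname{div}\bar u=0$ and $\|\bar p\|_{W^{1,t}(Q_4)}\le C$.

Let $\phi\in C_c^\infty(Q_3)$ and $\eta=\phi(\cdot/R)$. Apply Lemma 2.2 to $u$ with test field $\tilde\eta W\xi$, and to $W\xi$ with test field $\tilde\eta u$. On subtracting, the terms $\int\tilde\eta\nabla u:\nabla W\xi$ cancel. Since $|\nabla\tilde\eta|\le CR^{-3/4}$, (2.6) gives
$$\int P\operatorname{div}(\tilde\eta W\xi)-\int P_\xi\operatorname{div}(\tilde\eta u)=o(R^d).$$
As in Lemma 3.1, the two divergences, multiplied by $R$ and rescaled, are bounded in $L^t$. Also $\tilde\eta(R\,\cdot)\to\phi$ uniformly. So they converge weakly to $\operatorname{div}(\phi K\xi)$ and $\operatorname{div}(\phi\bar u)$. Therefore
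$$\int\bar p\,K\xi\cdot\nabla\phi=\int\phi\,\xi\cdot\bar u.$$
Thus $\bar u=-K\nabla\bar p$, and $\operatorname{div}K\nabla\bar p=0$ in $Q_3$. In particular, $\|\bar p\|_{C^2(Q_2)}\le C$.

Take $\xi=-\nabla\bar p(0)$. The rescaled coarse pressure of $u-W\xi$ converges to $\bar p+\xi\cdot x=\bar p(0)+O(|x|^2)$. Put
$$a_j=6^{2j}\limsup\|\nabla u-\nabla W\xi\|^2_{2,6^{-j}R}.$$
Then $a_0\le C$, and Lemma 3.2 gives $a_j\le Ca_{j-1}^{1/2}$ for $j\ge1$. Hence $\sup_ja_j\le C$. ∎

Fix $k$ so that $\vartheta=6^{-k-1}$ satisfies $C_*6^{-k}\le\frac12\vartheta^\alpha$. Let $\mathcal R$ be a large multiple of $\mathcal R_0$. For $u$ as in Theorem B, write $\operatorname{Exc}(L)=\inf_\xi\|\nabla u-\nabla W\xi\|_{2,L}$.

For $\mathcal R\le L\le R$, let $u_1\in V(Q_L)$ be the variational solution with force $f-f(0)$. By (2.9), $\|\nabla u_1\|_{2,L}\le CL^\alpha|f|_{C^\alpha}$. Since $f(0)$ is a gradient, $u-u_1-W\xi$ is free in $Q_L$ for every $\xi$. Lemma 5.1 gives
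$$\operatorname{Exc}(\vartheta L)\le\tfrac12\vartheta^\alpha\operatorname{Exc}(L)+CL^\alpha|f|_{C^\alpha}.$$
By iteration,
$$\operatorname{Exc}(L)\le C(L/R)^\alpha\big(\|\nabla u\|_{2,R}+R^\alpha|f|_{C^\alpha}\big).$$

Let $\xi_L$ attain $\operatorname{Exc}(L)$. By (5.2), $|\xi_{\vartheta L}-\xi_L|\le C\operatorname{Exc}(L)$ and $|\xi_R|\le C\|\nabla u\|_{2,R}$. Summing the geometric series bounds $|\xi_L|$, and hence $\|\nabla u\|_{2,L}$.

For the Liouville statement, take $\alpha>\beta$ and let $R\to\infty$. Then $\nabla u=\nabla W\xi$ on every large cube. By (5.2), $\xi$ does not depend on the cube, and $u=W\xi$ by (2.2). ∎

## 6. Rates: proof of Theorem C

Put $O=U/\varepsilon$, $u=u_\varepsilon(\varepsilon\,\cdot)$ and $g=\bar g(\varepsilon\,\cdot)$. If $U$ is bounded, first extend $\bar g$ to a field in $C_c^\infty(\mathbb R^d)$. In both cases $|g(x)|\le C(1+\varepsilon|x|)^{-d}$ and $|\nabla g(x)|\le C\varepsilon(1+\varepsilon|x|)^{-d-1}$. Define
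$$\kappa(z)=\varepsilon(1+\varepsilon|z|)^{-d-1}\mu(|z|),\qquad\|\kappa\|_{\ell^2}\le C\varepsilon^{1-d/2}\mu(1/\varepsilon).$$

**Step 1: the residual.** Let $u^0=\tilde g_jW_j$. By (2.5) and Theorem A,
$$[u^0-Wg]+[\nabla u^0-g_j\nabla W_j]+[\operatorname{div}u^0]=\mathcal O(\kappa)\quad\text{at each site}.\tag{6.1}$$
Let $\psi\in V_c(\mathbb R^d)$. The product rule, and Lemma 2.2 applied to $W_j$ with test field $\tilde g_j\psi$, give
$$\mathcal E(u^0,\psi)=\int\tilde g\cdot\psi+\int\Pi_j\,\psi\cdot\nabla\tilde g_j+\mathrm{Err},$$
$$|\mathrm{Err}|\le C\sum_z\|\nabla\tilde g\|_{L^\infty(\square_z)}\big(1+\|W\|_{H^1(Q_3(z))}\big)\|\psi\|_{H^1(\square_z)}.$$
Since $\Pi(z)=\mathcal O(\mu(|z|))$, it follows that
$$\Big|\mathcal E(u^0,\psi)-\int g\cdot\psi\Big|\le\sum_zZ_z\|\psi\|_{H^1(\square_z)},$$
where $Z_z=\mathcal O(\kappa(z))$ does not depend on $\psi$. By (2.2), the right side is at most $C\|\lambda Z\|_{\ell^2}\|\nabla\psi\|_{L^2}$.

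For compactly supported $\psi\in V(O)$ we have $\mathcal E(u,\psi)=\int g\cdot\psi$, and such $\psi$ are dense in $V(O)$. Therefore every $u^1\in V(O)$ satisfies
$$\|\nabla(u-u^1)\|_{L^2}\le\|\nabla(u^1-u^0)\|_{L^2(O)}+\mathcal O(\|\kappa\|_{\ell^2}).\tag{6.2}$$
It remains to construct $u^1\in V(O)$ with
$$\|u^1-u^0\|_{H^1(O)}=\mathcal O(\varepsilon^{-d/2}\mathfrak e).\tag{6.3}$$

**Step 2: the whole space.** The flow
$$J_i^*=\mathsf J[Kg]_i+D_k^-(g_j\sigma^j_{ik})$$
is divergence-free, because $\operatorname{div}Kg=0$ and $\sigma^j$ is skew. By Lemma 4.3 and the discrete product rule, $J^*(z)=g_j(z)\mathsf J[W_j](z)+\mathcal O(\kappa(z))$. The same expansion holds for $\mathsf J[u^0]$.

So $J=\mathsf J[u^0]-J^*$ is $\mathcal O(\kappa)$, and $\operatorname{div}J(z)=\int_{\square_z}\operatorname{div}u^0$. By (2.4), the field $u^1=u^0-\mathcal B(\operatorname{div}u^0,J)$ satisfies (6.3).

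**Step 3: bounded domains.** We cut off in a layer of random thickness. Let $\delta(x)=\operatorname{dist}(x,O^c)$, and let $\zeta$ be a mollification at scale 1 of the indicator of $\{\delta>10m\}$. Then $\zeta=0$ on $Q^z$ if $\delta(z)\le8m(z)$, and $\zeta=1$ on $Q^z$ if $\delta(z)\ge12m(z)$. We treat the two parts of $J^*$ separately.

*The Darcy flow.* The flux form of $K\bar g$ is a closed $(d-1)$-form whose restriction to $\partial U$ vanishes. Integrating it along normals gives a primitive in a collar of $\partial U$ that vanishes on $\partial U$. After rescaling, we obtain a smooth skew matrix field $\Sigma$ in a collar of $\partial O$ of width $c/\varepsilon$, with
$$\operatorname{div}\Sigma=Kg,\qquad|\Sigma|\le C\delta.$$
Outside an event of probability $Ce^{-c/\varepsilon}$, the layer $O\cap\{\delta\le13m\}$ lies in the half of the collar next to $\partial O$. On the exceptional event take $u^1=0$, which is consistent with (6.3).

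Otherwise, let $b$ equal $\operatorname{div}(\zeta\Sigma)$ in the collar, $Kg$ in the rest of $O$, and $0$ outside $O$. This field is smooth and divergence-free, and $|b|\le Cm$.

*The flux corrector.* To avoid a logarithm when $d=2$, we recentre $\sigma$ near the boundary. Take a deterministic Whitney partition of unity $(\phi_l)$ of $O$. Let $z_l$ be a site nearest to the centre of the $l$th Whitney cube, and put $\sigma^\sharp=\sum_l\phi_l\,\sigma(z_l)$. By Lemma 4.3, where $\delta\ge10$,
$$\sigma-\sigma^\sharp=\mathcal O(\mu(\delta)),\qquad D\sigma^\sharp=\mathcal O(\mu(\delta)/\delta).$$

Now define
$$u^\zeta=\widetilde{(\zeta g_j)}\,W_j,\qquad J_i=\mathsf J[u^\zeta]_i-\mathsf J[b]_i-D_k^-\big(\zeta g_j(\sigma-\sigma^\sharp)^j_{ik}\big).$$
Then $\operatorname{div}J(z)=\int_{\square_z}\operatorname{div}u^\zeta$. There are three kinds of sites.

* If $\delta\le8m$, then $u^\zeta=0$ on the cell and $J=0$.
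* If $\delta\ge12m$, then $u^\zeta=u^0$ on the cell. The computation of Step 2 gives $J=\mathcal O(\varepsilon\mu(1/\varepsilon)+\mu(\delta)/\delta)$.
* If $8m<\delta<12m$, then $\|u^\zeta\|_{H^1(\square_z)}=\mathcal O(1)$ and $J=\mathcal O(\mu(\delta))$.

The indicator of $\{\delta<12m\}$ is at most $13m/(1+\delta)$. So on every cell meeting $O$,
$$\|u^\zeta-u^0\|_{H^1(\square_z)}+[\operatorname{div}u^\zeta](z)+|J(z)|=\mathcal O\Big(\varepsilon\mu(1/\varepsilon)+\frac{\mu(\delta(z))}{1+\delta(z)}\Big).$$
Each layer $n\le\delta<n+1$ contains at most $C\varepsilon^{1-d}$ of these sites, and $\sum_n\mu(n)^2(1+n)^{-2}<\infty$. The $\ell^2$ norm of the bound is therefore at most $C\varepsilon^{(1-d)/2}$.

Put $u^1=u^\zeta-\mathcal B(\operatorname{div}u^\zeta,J)$. Only sites with $\delta>8m$ contribute, and for them $Q^z\Subset O$. Hence $u^1\in V(O)$, and (2.4) gives (6.3).

**Step 4: conclusion.** Rescaling (6.1)–(6.3) gives (1.2). The velocity bound in (1.3) follows by applying (2.2) to $u-u^1$, and then Hölder's inequality with $\|\lambda\|_{2a/(2-a),Q/\varepsilon}=\mathcal O(1)$.

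The coarse pressure is defined on $Q'/\varepsilon$ outside an event of probability $Ce^{-c/\varepsilon}$, on which we set $P_\varepsilon=0$. Put
$$\hat p(z)=\varepsilon^{-1}\int\bar p(\varepsilon x)\rho_z(x)\,dx=\varepsilon^{-1}\bar p(\varepsilon z)+\mathcal O(1).$$
Insert $f=\bar g+\nabla\bar p$ into (2.7), and subtract $g_j(z)$ times (2.7) for $W_j$. This yields
$$|D(P-\hat p-g_j\Pi_j)(z)|\le Cm(z)^d\|\nabla u-g_j\nabla W_j\|_{L^2(Q^z)}+\mathcal O(\varepsilon\mu(1/\varepsilon)).$$
By (1.2), and the summation used for (2.8) and (2.9), the norm $\|\cdot\|_{t,Q'/\varepsilon}$ of the right side is $\mathcal O(\mathfrak e)$. Apply (2.10), multiply by $\varepsilon$, and use $\varepsilon g_j\Pi_j=\mathcal O(\varepsilon\mu(1/\varepsilon))$. This proves the pressure bound in (1.3).

**Step 5: the lower bound.** In models (b) and (c), the law of $\mathcal F$ is invariant under all translations. By Theorem B, $W_j$ is the unique free solution with bounded mean energy and spatial average $Ke_j$. So $(\mathcal F,W)$ is $\mathbb R^d$-stationary. In particular, the trace of $W$ satisfies $\mathbb EW(y)=K$ and $\mathbb E|W(y)|^2\le C$ for almost every $y\in\partial O$.

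Let $A_y$ be the event that the inward normal segment of length $T$ at $y$ meets $\mathcal F^c$ in a set of positive length. By finite range of dependence, $\mathbb P[A_y^c]\to0$ as $T\to\infty$, uniformly in $y$ and $\varepsilon$. Fix $T$ so large that
$$\mathbb E\big[|W(y)g(y)|1_{A_y}\big]\ge\tfrac12|Kg(y)|.$$
The field $w=u-Wg$ vanishes almost everywhere on $\mathcal F^c$ and equals $-Wg$ on $\partial O$. Hence, for almost every $y$,
$$|W(y)g(y)|^21_{A_y}\le CT\int_0^T|\nabla w(y-\tau n)|^2\,d\tau.$$
Take expectations and integrate over $\partial O$. For small $\varepsilon$, this gives
$$\mathbb E\|\nabla w\|^2_{L^2(O)}\ge c\,\varepsilon^{1-d}\int_{\partial U}|\bar g|^2.$$
The term $W_j\otimes\nabla g_j$ in $\nabla w$ has $L^2$ norm $\mathcal O(\varepsilon^{1-d/2})$, which is of lower order. Rescaling completes the proof. ∎

## 7. Verification of the examples

Let $\mathcal F_0$ be one of the models (a)–(c), and let $L$ be a large odd integer. Call a component of $\mathcal F_0$ *large* if its diameter exceeds $L/2$. Let $\mathcal F$ be $L^{-1}$ times the union of the large components, and let $\omega_z$ be the random data in $L\square_z$. Whether $x\in\mathcal F$ is determined by $\mathcal F_0\cap Q_L(Lx)$, so the locality assumption holds.

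Removing the small components does not affect the theorems. The Stokes problem decouples over components, and we put $W=0$ in each removed one. In a removed pore a constant force produces no flow. So its contribution is controlled by the oscillation of the force over the pore. This is $O(|f|_{C^\alpha})$ in Theorem B and $O(\varepsilon)$ in Theorem C.

Consider the following event.

> **(LU)** The cube $Q_{L/2}$ meets a large component and contains solid of positive measure. All points of $Q_{3L/2}$ that lie in large components are connected within $\mathcal F_0\cap Q_{3L}$.

We claim that its probability tends to 1 as $L\to\infty$. The first sentence follows from ergodicity, since the fluid percolates.

For the second sentence in models (a) and (b), we use the theorem of Penrose and Pisztora [PP]. Throughout the supercritical phase, with probability tending to 1, the configuration restricted to a box has exactly one cluster whose diameter exceeds a fixed small fraction of the side. Apply this to $Q_{5L/2}$ with diameter $L/4$.

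In model (c), the diameter of a cluster of balls has an exponential tail [MR]. So with probability tending to 1, every cluster meeting $Q_{3L}$ has diameter at most $L/10$. A point of a large fluid component is not enclosed by any such cluster. Two such points in $Q_{3L/2}$ can be joined by following the segment between them and passing around each cluster it meets. The detour follows the outer boundary of a thin neighbourhood of the cluster, which is connected and avoids the other clusters. This proves the claim.

On (LU), the set $\mathcal F\cap Q_{3/2}$ lies in a single component of $\mathcal F\cap Q_3$. In (a) and (b), this component is a finite union of bounded convex open sets. In (c), it is almost surely a Lipschitz domain, because the spheres and the faces of the cube meet transversally. In each case, Bogovskiĭ's theorem [Ga, Section III.3] gives a bounded right inverse of the divergence from mean-zero $L^2$ to $H^1_0$.

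Thus, on (LU), conditions (G1) and (G2) hold at the origin for some finite random $M$. Choose $L$ so that (LU) fails with probability less than $c_d/2$, and then choose a large deterministic $M$. This proves (H). ∎

For model (c) with $d\ge3$, there are also intensities at which both phases percolate. The theorems apply at any such intensity for which the probability of (LU) tends to 1. We do not prove that percolation statement here.
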